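\documentclass[leqno]{report}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BS}{{}^{\N}\N}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\nonM}{\mathrm{non}(\mathcal{M})}
\newcommand{\restrict}{\mathord{\upharpoonright}}
\newcommand{\concat}{{}^{\frown}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\lab}{lab}

\title{Maximal Cofinitary Groups Are\\ Oligomorphic and Never Closed}
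\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\chapter{Introduction}

A group of permutations of the natural numbers is an almost disjoint
family exactly when each of its members other than the identity has
only finitely many fixed points.  Such groups were studied by Truss
\cite{T} and Adeleke \cite{A} and surveyed by Cameron \cite{C}.  The
maximal ones have since been investigated alongside the other kinds of
maximal almost disjoint families.

\begin{definition}
  A subgroup of $\Sym(\N)$ is \emph{cofinitary} if each of its
  non-identity members has finitely many fixed points.  It is a
  \emph{maximal cofinitary group} if moreover no larger subgroup of
  $\Sym(\N)$ is cofinitary.
\end{definition}

By Zorn's lemma every cofinitary group lies in a maximal one.  That
argument does not say how a maximal cofinitary group acts, or how
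complicated it is as a set of reals.  Our main results are that every
maximal cofinitary group has finitely many orbits on each $\N^k$, and
that consequently none is closed.  This answers two questions from
Kastermans' thesis \cite{K}.  We also remove Martin's axiom from two
of the existence theorems stated there.  All our results are theorems
of $\ZFC$.

\section{Definability}

We give $\Sym(\N)$ the topology it inherits from Baire space $\BS$.  A
set $K \subseteq \BS$ is \emph{eventually bounded} if one function
eventually dominates all of its members.  Every $K_\sigma$ set is of
this kind.

\begin{theorem}[\cite{K,Kcomp}]
  \label{thm:Ksigma}
  No maximal cofinitary group is eventually bounded.
\end{theorem}

It was conjectured that no maximal cofinitary group is Borel (see
\cite{K}).  Horowitz and Shelah \cite{HS} refuted this, Schrittesser
\cite{S} found an arithmetical example, and Mejak and Schrittesser
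then obtained the best upper bound so far.

\begin{theorem}[\cite{MS}]
  \label{thm:MS}
  There is an $F_\sigma$ maximal cofinitary group that is a free group.
\end{theorem}

A $G_\delta$ subgroup of a Polish group is closed \cite[9.6]{Ke}.  So
all that remained of the problem of the least Borel complexity was the
following.

\begin{question}[\cite{K}; see also \cite{S,MS}]
  Can a maximal cofinitary group be closed?
\end{question}

Closed cofinitary groups are plentiful: by Hjorth \cite{Hj}, every
closed subgroup of $\Sym(\N)$ is a continuous homomorphic image of
one.  Mejak and Schrittesser observed that a closed maximal cofinitary
group cannot be a free product.  This obstruction is not general, as
Schembecker \cite{Sch} has constructed definable maximal cofinitary
groups that are not free products.  We show that the answer is no, in
a form that also contains Theorem \ref{thm:Ksigma}.

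\begin{theorem}
  \label{thm:closed}
  No maximal cofinitary group is closed, and hence none is $G_\delta$.
  More generally, if $H$ is a closed cofinitary group and $K \subseteq
  \Sym(\N)$ is eventually bounded, then $HK$ contains no maximal
  cofinitary group.
\end{theorem}

Thus $F_\sigma$ is the optimal complexity.  We have not been able to
settle the following stronger form of the question.

\begin{question}
  Can a maximal cofinitary group carry a Polish group topology finer
  than the one it inherits from $\Sym(\N)$?
\end{question}

\section{Orbits and Isomorphism Types}

Theorem \ref{thm:closed} comes from a result on orbits.  Two earlier
theorems say that a maximal cofinitary group must be large.  In the
first, $\nonM$ is the least size of a non-meager set of reals.

\begin{theorem}[\cite{BSZ}]
  \label{thm:BSZ}
  Every maximal cofinitary group has cardinality at least $\nonM$.
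\end{theorem}

\begin{theorem}[\cite{K,Kiso}]
  \label{thm:Korbits}
  Every maximal cofinitary group has only finitely many orbits on $\N$.
\end{theorem}

\begin{definition}
  A subgroup of $\Sym(\N)$ is \emph{oligomorphic} if for each $k$ its
  coordinatewise action on $\N^k$ has finitely many orbits.
\end{definition}

Kastermans \cite{K} asked whether every maximal cofinitary group is
oligomorphic.  He pointed out that a closed one would then be the
automorphism group of a countably categorical structure.  We answer
his question with a common strengthening of Theorems \ref{thm:BSZ} and
\ref{thm:Korbits}.

\begin{theorem}
  \label{thm:oligo}
  Every maximal cofinitary group is oligomorphic, and so is each of
  its subgroups of index less than $\nonM$.
\end{theorem}

The bound on the index cannot be raised in $\ZFC$, since under the
continuum hypothesis the trivial subgroup has index $\nonM$.

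In the other direction, Kastermans \cite{K,Kiso} showed from Martin's
axiom that a maximal cofinitary group can have any finite number of
finite orbits together with any positive finite number of infinite
orbits.  We prove this without the axiom, and with groups of the least
possible complexity.

\begin{theorem}
  \label{thm:prescribed}
  Let $\N$ be partitioned into finitely many pieces, and let $P$ be
  the group of all permutations that preserve each piece.  There is an
  $F_\sigma$ maximal cofinitary group that is free and is a dense
  subgroup of $P$.  In particular its orbits are exactly the pieces.
\end{theorem}

With one piece this gives another proof of Theorem \ref{thm:MS}.  Not
every closed oligomorphic group can play the role of $P$.  For example,
let $\Sym(\N)$ act on the first coordinate of $\N \times \{0,1\}$.  Any
cofinitary subgroup of this group stays cofinitary when we adjoin the
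map that exchanges the two copies of $\N$.

Blass observed that a maximal cofinitary group is never abelian (see
\cite{Kiso}).  Theorem \ref{thm:oligo} gives much more.

\begin{corollary}
  \label{cor:laws}
  A maximal cofinitary group satisfies no nontrivial group law, and
  its centralizer in $\Sym(\N)$ is finite.  In particular it is not
  solvable, it does not have finite exponent, and its center is finite.
\end{corollary}

Every finite abelian group does occur as the center, by \cite{Sch}.
Finally, the second sentence of the next theorem was obtained from
Martin's axiom in \cite{K,Kiso}.

\begin{theorem}
  \label{thm:universal}
  The free product of continuum many countable groups is isomorphic to
  a cofinitary group.  Hence some maximal cofinitary group contains a
  copy of every countable group.
\end{theorem}

The proofs of Theorems \ref{thm:closed} and \ref{thm:oligo} are short.
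They are in Section \ref{sec:basics} and Subsections \ref{sec:oligo}
and \ref{sec:closed}, which can be read on their own.

\chapter{Cofinitary Groups}

This chapter contains the proofs.  We use the following notation.  For
$X \subseteq \Sym(\N)$ and $A \subseteq \N$, the set $X[A]$ is $\{g(a)
: g \in X,\ a \in A\}$, and $g[A]$ is $\{g\}[A]$.  For a group $H$ and
a finite $F \subseteq \N$, $H_F$ is the pointwise stabilizer of $F$ in
$H$; it has countable index in $H$.  The length of a sequence or word
$w$ is $\lh(w)$.  Words are evaluated from right to left, and the
numbers visited when a word is applied to $n$ form the \emph{evaluation
path} of $n$.  A given number lies on only finitely many evaluation
paths of a given word.

\section{Basics}
\label{sec:basics}

We start with a sufficient condition for a cofinitary group not to be
maximal.  It isolates the mechanism of Kastermans' proofs of Theorems
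\ref{thm:Ksigma} and \ref{thm:Korbits}, in which a new generator is
built from pairs that each contain a number out of reach of the
earlier ones.

\begin{definition}
  An \emph{escape function} for $G \leq \Sym(\N)$ is a function $\beta$
  from the finite subsets of $\N$ to $\N$ such that for every $g \in
  G$ we have $\beta(A) \notin g[A]$ for all but finitely many $A$.
\end{definition}

\begin{lemma}[Escape Lemma]
  \label{lem:escape}
  A cofinitary group that has an escape function is not maximal.
\end{lemma}

\begin{proof}
  Let $\beta$ be an escape function for the cofinitary group $G$.
  Since $\Id \in G$, after changing finitely many values we may assume
  that $\beta(A) \notin A$ for all $A$.

  We define $h = \bigcup_s h_s$, starting from $h_0 = \emptyset$.  Let
  $a_s$ be the least number outside $\dom(h_s)$ if $s$ is even, and
  the least number outside $\ran(h_s)$ if $s$ is odd.  Put
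  \[
    A_s = \dom(h_s) \cup \ran(h_s) \cup \{a_s\}, \qquad b_s = \beta(A_s).
  \]
  Form $h_{s+1}$ by adding $(a_s,b_s)$ if $s$ is even and $(b_s,a_s)$
  if $s$ is odd, and call this \emph{pair $s$}.  Then $h$ is a
  permutation, the sets $A_s$ are strictly increasing, and the $b_s$
  are distinct.

  An element of the free product $G * \langle x \rangle$, with $x$ of
  infinite order, is conjugate either to an element of $G$ or to a word
  \[
    w(x) = x^{\eps_l} g_l \cdots x^{\eps_1} g_1
    \qquad (l \geq 1,\ g_i \in G,\ \eps_i = \pm 1)
  \]
  in which $g_i \neq \Id$ whenever $\eps_{i-1} = -\eps_i$.  Here
  indices are read modulo $l$.  We show that every such $w(h)$ has
  finitely many fixed points.  It follows that $h \notin G$ and that
  $\langle G,h \rangle$ is cofinitary.

  Choose $t$ so that for all $s \geq t$ and all $i$ the number $b_s$
  is outside $g_i[A_s] \cup g_i^{-1}[A_s]$, and is not fixed by $g_i$
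  unless $g_i = \Id$.  Let $u_0$ be a fixed point of $w(h)$, and put
  $v_i = g_i(u_{i-1})$ and $u_i = h^{\eps_i}(v_i)$, so that $u_l =
  u_0$.  Let $s$ be largest such that pair $s$ is used in this
  evaluation.  All the $u_i$ and $v_i$ are in $A_s \cup \{b_s\}$.

  Suppose $s \geq t$.  For some $i$, one of $u_{i-1}$ and $v_i$ is
  $b_s$.  Neither $g_i$ nor $g_i^{-1}$ maps a member of $A_s$ to $b_s$,
  so both are $b_s$, and therefore $g_i = \Id$.  No earlier pair
  contains $b_s$.  So $h^{\eps_{i-1}}$ uses pair $s$ to arrive at
  $b_s$, and $h^{\eps_i}$ uses pair $s$ to leave it.  This gives
  $\eps_{i-1} = -\eps_i$, contrary to the form of $w$.  Hence $s < t$,
  and $u_0$ belongs to the finite set $A_t$.
\end{proof}

We also need two standard facts about oligomorphic groups.

\begin{lemma}
  \label{lem:stab}
  If $H_F$ has finitely many orbits on $\N$ for every finite $F$, then
  $H$ is oligomorphic.
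\end{lemma}

\begin{proof}
  Suppose $\bar t_1, \ldots, \bar t_r$ represent the orbits of $H$ on
  $\N^k$.  Each orbit on $\N^{k+1}$ contains a tuple $(\bar t_i,a)$,
  and $a$ can be taken from a set of representatives for the orbits of
  the stabilizer of $\bar t_i$.  Now use induction on $k$.
\end{proof}

\begin{lemma}
  \label{lem:EM}
  A closed oligomorphic subgroup $H$ of $\Sym(\N)$ contains a copy of
  $\Aut(\Q,<)$, and it is not cofinitary.
\end{lemma}

\begin{proof}
  The results quoted here are in \cite[Sections 4.1, 7.3 and 11.2]{Ho}.
  Let $\mathfrak{A}$ be the structure on $\N$ with one relation for
  each orbit of $H$ on each $\N^k$.  Its language is countable, and $H
  = \Aut(\mathfrak{A})$ because $H$ is closed.  Since $H$ is
  oligomorphic, the Ryll-Nardzewski theorem says that every countable
  model of the theory of $\mathfrak{A}$ is isomorphic to $\mathfrak{A}$.

  Add Skolem functions to $\mathfrak{A}$.  By the
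  Ehrenfeucht--Mostowski theorem, the theory of the expansion has a
  model generated by an indiscernible sequence $\langle c_q : q \in \Q
  \rangle$ of distinct elements.  For each $\alpha \in \Aut(\Q,<)$ the
  map $c_q \mapsto c_{\alpha(q)}$ extends uniquely to an automorphism
  of this model.  The model is countable, so we may identify its
  reduct with $\mathfrak{A}$.  This embeds $\Aut(\Q,<)$ in $H$.  If
  $\alpha$ fixes the negative rationals and doubles the others, then
  its image is not the identity and fixes $c_q$ for all $q < 0$.
\end{proof}

\section{Orbits}

\subsection{Every Maximal Cofinitary Group Is Oligomorphic}
\label{sec:oligo}

Here we prove Theorem \ref{thm:oligo}.  The point is that all members
of a right coset $Ht$ send a given number into the same $H$-orbit.  So
if $H$ has infinitely many orbits, a whole coset is no harder to
escape than a single permutation.

We use Bartoszy\'nski's theorem \cite[Section 2.4]{BJ} that, given
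fewer than $\nonM$ functions from a countably infinite set to $\N$,
there is a function that agrees with each of them at only finitely
many points.  To show that the whole group is oligomorphic only
countably many functions are needed, and then this is a plain
diagonalization.

\begin{proof}[Proof of Theorem \ref{thm:oligo}]
  Let $G$ be a maximal cofinitary group.  Since $\nonM$ is
  uncountable, if $H \leq G$ has index less than $\nonM$ then so does
  each $H_F$.  By Lemma \ref{lem:stab} it is therefore enough to show
  that every such $H$ has finitely many orbits on $\N$.

  Suppose $H$ has infinitely many, and write $G = \bigcup_{t \in T}
  Ht$ with $|T| < \nonM$.  For each nonempty finite $A \subseteq \N$
  choose a surjection $\pi_A$ from $\N$ onto the countable set
  ${}^{A}\N$ that is constant on each $H$-orbit.  Let $I$ be the set
  of pairs $(A,a)$ with $A$ finite and $a \in A$.  For $t \in T$
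  define $f_t : I \to \N$ by
  \[
    f_t(A,a) = \pi_A(t(a))(a).
  \]
  Let $f : I \to \N$ agree with each $f_t$ only finitely often.  Choose
  $\beta(A)$ so that $\pi_A(\beta(A))(a) = f(A,a)$ for all $a \in A$,
  and let $\beta(\emptyset) = 0$.

  If $g \in Ht$ and $\beta(A) = g(a)$ with $a \in A$, then $\beta(A)$
  and $t(a)$ are in the same $H$-orbit, so $f(A,a) = f_t(A,a)$.  For a
  given $g$ this can happen for only finitely many $A$.  Thus $\beta$
  is an escape function for $G$, contradicting Lemma \ref{lem:escape}.
\end{proof}

\subsection{A Maximal Cofinitary Group With Prescribed Orbits}
\label{sec:construction}

In this subsection we construct the group for Theorem
\ref{thm:prescribed}.  Its complexity is computed in Subsection
\ref{sec:Fsigma}.

The strategy is that of Horowitz and Shelah \cite{HS}, as developed by
Schrittesser \cite{S}: a permutation $f$ either agrees infinitely
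often with a member of the group already, or there is a generator that
is allowed to copy infinitely many of its values.  The counting
argument behind the blocks $B_n$ below is adapted from those papers,
and the nested sets $D_\sigma$ play the part of the good sequences of
\cite{Scomp,MS}.  We replace their finite groups and surgery by a
forest, and we let a generator copy values in several orbits at once.

Let $O_1, \ldots, O_m$ be the infinite pieces of the partition, and
let $E$ be the union of the finite pieces.  Partition $\N \setminus E$
into sets $S$, $R$ and $C$, each meeting every $O_i$ in an infinite
set.  The set $R$ is there for the computation of the complexity.

\subsubsection*{Plans and Their Permutations}

\begin{definition}
  \leavevmode
  \begin{enumerate}
  \item[(i)] A \emph{start} is a permutation of a nonempty interval
    $[0,n) \supseteq E$ that maps each number into its own piece.
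  \item[(ii)] An \emph{entry} is a nonempty set of pairs $(x,y)$, where
    $x \in S$ and $y \neq x$ is in the same piece as $x$, with at most
    one pair from each piece.  We call $x$ a \emph{source} and $y$ a
    \emph{target}.
  \item[(iii)] A \emph{plan} is a finite or infinite sequence
    consisting of a start followed by entries, such that every number
    in an entry is larger than all numbers in the earlier terms.
  \item[(iv)] The \emph{height} $\hgt(\sigma)$ of a finite plan is one
    more than the largest number occurring in it.
  \end{enumerate}
\end{definition}

We have $\hgt(\sigma) \geq \lh(\sigma)$, and there are finitely many
plans of each height.  We write $[\sigma]$ for the nonempty set of
infinite plans that extend $\sigma$.  These sets are a basis for the
topology on the infinite plans.

Next we arrange $\N$ as a forest.  For $a \in \N \setminus E$ let
$\Lambda_a$ be the set of plans of height at most $a$ if $a \notin R$,
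and the set of plans of length $a+1$ if $a \in R$.  Fix an injective
map
\[
  (a,\eps,\sigma) \mapsto c(a,\eps,\sigma) \in C
  \qquad (a \in \N \setminus E,\ \eps = \pm 1,\ \sigma \in \Lambda_a)
\]
such that $c(a,\eps,\sigma)$ is larger than $a$ and in the same piece.
We call $b = c(a,\eps,\sigma)$ a \emph{child} with \emph{parent} $a$,
\emph{sign} $\eps$ and \emph{label} $\lab(b) = \sigma$.  Numbers that
are not children are \emph{roots}; these include all members of $S
\cup R$.  Passing repeatedly to the parent leads from any $y$ to a
root $\rt(y)$, and the number of steps is the \emph{depth} of $y$.  A
number outside $R$ has finitely many children.  So each $x \in S$ is
the root of only finitely many numbers of any given depth.

Put $\delta(y) = -\eps$ if $y$ is a child of sign $\eps$, and
$\delta(y) = 1$ if $y$ is a root.  For an infinite plan $z$ and a
number $a$ outside the domain of its start, define $\lambda_z(a) \in
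\Lambda_a$ to be the longest initial segment of $z$ of height at most
$a$ if $a \notin R$, and to be $z \restrict (a+1)$ if $a \in R$.  We
now define a permutation $g_z$ in three steps.
\begin{enumerate}
\item $g_z$ extends the start of $z$.
\item For each pair $(x,y)$ in an entry of $z$, set
  $g_z^{\delta(y)}(x) = y$.
\item Go through the numbers $a$ outside the domain of the start in
  increasing order.  For $\eps = \pm 1$, if $g_z^{\eps}(a)$ is not yet
  defined, set $g_z^{\eps}(a) = c(a,\eps,\lambda_z(a))$.  We then say
  that $z$ \emph{uses} this child.
\end{enumerate}

The first two steps involve pairwise disjoint sets of numbers, so they
do not conflict.  In the third step, setting $g_z^{\eps}(a) = b$ also
defines $g_z^{-\eps}(b)$, and we check that this was undefined.  The
child $b$ is not in the domain of the start and is not a source.  If
it is a target, then the second step defined $g_z^{-\delta(b)}(b) =
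g_z^{\eps}(b)$, which is the other value.  The earlier part of the
third step defined values only at numbers $\leq a$ and at other
children.  So $g_z$ is a permutation, and $g_z \in P$.

The values $g_z^{\pm 1}(a)$, and the children of $a$ that $z$ uses,
depend only on $z \restrict (a+1)$.  Hence $z \mapsto g_z$ is
continuous, and for each child $b$ the set
\[
  U_b = \{ z : z \text{ uses } b \}
\]
is an open subset of $[\lab(b)]$.

We picture $g_z$, outside the domain of the start, as a directed
graph.  Each pair $(x,y)$ in an entry gives a \emph{catch edge} with
tail $x$ and head $y$.  Each child used by $z$ gives a \emph{tree edge}
whose tail is the child and whose head is its parent.  Every value
$g_z^{\eps}(a)$ outside the start was defined by exactly one edge.  We
say that this step of an evaluation crosses that edge \emph{forwards}
if $a$ is its tail, and \emph{backwards} otherwise.  The opposite
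crossing of the same edge is made by $g_z^{-\eps}$.

\subsubsection*{Admissible Plans}

Define finite sets $L_n$ and $B_n$ by recursion.  Let
\[
  L_n = [0,n] \cup E \cup
  \{ y : \rt(y) \in B_0 \cup \cdots \cup B_{n-1}
     \text{ and $y$ has depth at most } n \},
\]
and let the \emph{block} $B_n$ be a finite subset of $S \setminus L_n$
with more than $|L_n| + m^2$ members in each $O_i$.  The blocks are
pairwise disjoint.

By repeatedly splitting infinite sets, assign to each finite plan
$\sigma$ an infinite set $D_\sigma$ of numbers $\geq \hgt(\sigma)$, so
that $D_\tau \subseteq D_\sigma$ if $\tau$ extends $\sigma$, and
$D_\sigma \cap D_\tau = \emptyset$ if $\sigma$ and $\tau$ are
incomparable.

Call a pair $(x,y)$ in an entry \emph{returning} if $\rt(y) = x$.  We
define admissibility of plans together with a relation $\ll$.

\begin{definition}
  \label{def:admissible}
  Let $y$ and $y'$ have roots in $S$ and the same depth $d \geq 1$.
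  Let $\rt(y) = b_0, b_1, \ldots, b_d = y$ and $\rt(y') = b'_0, b'_1,
  \ldots, b'_d = y'$ be the paths to them in the forest.  We write $y
  \ll y'$ if for each $l = 1, \ldots, d$
  \begin{itemize}
  \item $b_l$ and $b'_l$ have the same sign,
  \item $\lab(b'_l)$ is admissible and longer than $\lab(b_l)$, and
  \item $[\lab(b'_l)] \subseteq U_{b_l}$.
  \end{itemize}
  Every plan of length one is \emph{admissible}.  A plan $\sigma
  \concat e$ is \emph{admissible} if $\sigma$ is admissible and the
  following hold.
  \begin{enumerate}
  \item[(A1)] For some $n \in D_\sigma$, all sources of $e$ are in $B_n$
    and no target of $e$ is in $L_n$.
  \item[(A2)] There are no returning pairs $(x,y)$ in $\sigma$ and
    $(x',y')$ in $e$ with $y \ll y'$.
  \end{enumerate}
\end{definition}

This is a legitimate recursion on height.  Indeed $b'_{l-1} \notin R$,
so the labels whose admissibility is consulted in (A2) have height at
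most $b'_{l-1} < y' < \hgt(\sigma \concat e)$.

Let $Z$ be the closed set of infinite plans all of whose finite
initial segments are admissible.  Our group is
\[
  G = \langle g_z : z \in Z \rangle .
\]

If an entry $e$ satisfies (A1) for $\sigma$, then all its numbers
exceed $n \geq \hgt(\sigma)$, so $\sigma \concat e$ is a plan.  In
particular we can extend any admissible $\sigma$ by $\{(x,y)\}$, where
$n \in D_\sigma$, $x \in B_n \cap O_1$ and $y \in (R \cap O_1)
\setminus L_n$.  So every start begins some member of $Z$.  Every
nonempty open subset of $P$ contains all members of $P$ that extend a
suitable start, and this start can be taken as long as we like.  Hence
$G$ is dense in $P$.

\subsubsection*{The Group Is Cofinitary}

In the next lemma, edges of different plans count as different edges.

\begin{lemma}
  \label{lem:tails}
  Let $\sigma_1, \ldots, \sigma_k$ be pairwise incomparable finite
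  plans.  There is a number $N \geq \max_i \hgt(\sigma_i)$ such that
  the following hold for all choices of $z_i \in Z \cap [\sigma_i]$.
  \begin{enumerate}
  \item[(i)] For each $n$ and $j$, at most one catch edge of $z_1,
    \ldots, z_k$ has its tail in $(B_n \cap O_j) \setminus [0,N)$.
  \item[(ii)] Each $v \geq N$ is the tail of at most one edge of $z_1,
    \ldots, z_k$.
  \item[(iii)] If a step in the evaluation of a reduced word in
    $g_{z_1}, \ldots, g_{z_k}$ crosses an edge backwards and ends at a
    number $v \geq N$, then the next step also crosses an edge backwards.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A source of $z_i$ that is at least $\hgt(\sigma_i)$ belongs to an
  entry after $\sigma_i$, so it lies in a block $B_n$ with $n \in
  D_{\sigma_i}$.  The sets $D_{\sigma_i}$ are disjoint, so $n$
  determines $i$.  Once a plan in $Z$ has a source in $B_n$ its height
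  exceeds $n$, so no later entry has one there.  An entry has at most
  one source in $O_j$.  This proves (i) for any $N \geq \max_i
  \hgt(\sigma_i)$.

  Tails of catch edges are roots, and tails of tree edges are children.
  So for (ii) it remains to consider a child $c(a,\eps,\tau)$ used by
  both $z_i$ and $z_j$, where $i \neq j$.  Then $\tau =
  \lambda_{z_i}(a)$ is a common initial segment of $z_i$ and $z_j$, so
  it is a proper initial segment of $\sigma_i$.  By the definition of
  $\lambda_{z_i}$ this forces $a < \hgt(\sigma_i)$.  That leaves
  finitely many children, depending only on $\sigma_1, \ldots,
  \sigma_k$, and we take $N$ above them.

  In (iii), the next step crosses some edge because $v \geq N$.  If it
  did so forwards, then by (ii) it would recross the edge just used,
  and the two letters would cancel.
\end{proof}

\begin{lemma}
  \label{lem:cofinitary}
  If $z_1, \ldots, z_k \in Z$ are distinct, then every nonempty reduced
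  word in $g_{z_1}, \ldots, g_{z_k}$ has finitely many fixed points.
  So $G$ is cofinitary and free.
\end{lemma}

\begin{proof}
  Suppose $w$ is a counterexample.  After conjugating we may assume it
  is cyclically reduced.  Choose pairwise incomparable initial segments
  of the $z_i$, and take $N$ as in Lemma \ref{lem:tails} and above the
  blocks $B_n$ with $n \leq \lh(w)$.  Infinitely many fixed points have
  evaluation paths that stay above $N$.  We read these closed paths
  cyclically.  By Lemma \ref{lem:tails}(iii), each is crossed entirely
  forwards or entirely backwards.  Replacing $w$ by $w^{-1}$ if
  necessary, we have infinitely many that are crossed forwards.

  Consider one of them.  Forward steps along tree edges decrease, so
  the path crosses a catch edge $(x,y)$, say with $x \in B_n$.  From
  $y$ it passes from child to parent until it reaches $\rt(y)$.  This
  root is the source of the next catch edge on the path, say in
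  $B_{n'}$.  The depth of $y$ is less than $\lh(w) < n$, and $y \notin
  L_n$ by (A1), so $n' \geq n$.  Going once around the path, we see
  that all its sources are in the same block.  The path stays in one
  piece, so $\rt(y) = x$ by Lemma \ref{lem:tails}(i).  Thus $(x,y)$ is
  returning, and each child on the way from $y$ to $x$ is used by one
  of $z_1, \ldots, z_k$.

  By the pigeonhole principle there are $d \geq 1$, signs $\eps_1,
  \ldots, \eps_d$, and plans $z, z^1, \ldots, z^d$ among $z_1, \ldots,
  z_k$ with the following property.  The plan $z$ has infinitely many
  returning pairs $(x,y)$ for which the path in the forest is $x = b_0,
  b_1, \ldots, b_d = y$, where $b_l$ has sign $\eps_l$ and is used by
  $z^l$.

  Fix one such pair $(x,y)$, and let $(x',y')$ run through the later
  ones.  We have $b'_{l-1} \geq x'$ and $b'_{l-1} \notin R$.  So
  $\lab(b'_l) = \lambda_{z^l}(b'_{l-1})$ is an initial segment of $z^l$
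  whose length tends to infinity.  It is admissible because $z^l \in
  Z$.  Since $U_{b_l}$ is an open set containing $z^l$, eventually
  $[\lab(b'_l)] \subseteq U_{b_l}$ for every $l$.  So eventually $y \ll
  y'$, and this contradicts (A2) for $z$.
\end{proof}

\subsubsection*{The Group Is Maximal}

The next lemma shows that (A2) is an obstacle only for permutations
that the group has dealt with already.

\begin{lemma}
  \label{lem:chain}
  If $y_0 \ll y_1 \ll y_2 \ll \cdots$, then the $y_j$ are distinct, and
  there is $u \in G$ with $u(\rt(y_j)) = y_j$ for all $j$.
\end{lemma}

\begin{proof}
  Let $b^j_0, \ldots, b^j_d$ be the path from $\rt(y_j)$ to $y_j$, and
  let $\eps_l$ be the common sign of the children $b^j_l$.  For each $l
  \geq 1$ the labels $\lab(b^j_l)$ increase in length with $j$, so the
  $y_j$ are distinct.  Moreover
  \[
    [\lab(b^{j+1}_l)] \subseteq U_{b^j_l} \subseteq [\lab(b^j_l)] .
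  \]
  So these labels form a chain.  Their union $z^l$ is in $Z$, because
  they are admissible for $j \geq 1$, and $z^l$ uses every $b^j_l$.
  Take $u = g_{z^d}^{\eps_d} \cdots g_{z^1}^{\eps_1}$.
\end{proof}

\begin{lemma}
  \label{lem:maximal}
  $G$ is a maximal cofinitary group.
\end{lemma}

\begin{proof}
  Suppose that $f \in \Sym(\N) \setminus G$ and that $\langle G,f
  \rangle$ is cofinitary.  Then $f$ agrees with each member of $G$ only
  finitely often.  In particular there is $n^*$ above all fixed points
  of $f$.  We construct $z \in Z$ such that $\langle g_z,f \rangle$ is
  not cofinitary.

  \emph{Step 1: an entry for each block.}  Let $n \geq n^*$.  For each
  $i$, more than $m^2$ members of $B_n \cap O_i$ are mapped by $f$
  outside $L_n$.  So there are an index $\varphi(i)$ and a set $A_i
  \subseteq B_n \cap O_i$ of size $m+1$ with $f[A_i] \subseteq
  O_{\varphi(i)} \setminus L_n$.  Let $i_1, \ldots, i_r$ be a cycle of
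  $\varphi$.  That is, these indices are distinct and $\varphi(i_j) =
  i_{j+1}$, where subscripts are read modulo $r$.

  Choose $x_j \in A_{i_j}$.  If $r \geq 2$, choose them so that
  $\rt(f(x_j)) \neq x_{j+1}$ for all $j$.  This is possible because
  each of these $r \leq m$ requirements excludes at most a fraction
  $1/(m+1)$ of the choices.  Then
  \[
    e_n = \{ (x_{j+1}, f(x_j)) : 1 \leq j \leq r \}
  \]
  is an entry with sources in $B_n$ and targets outside $L_n$.  If it
  contains a returning pair, then $r = 1$ and $e_n = \{(x_1,f(x_1))\}$.

  Put $\delta_j = \delta(f(x_j))$, and call $\pi = (i_1, \ldots, i_r;
  \delta_1, \ldots, \delta_r)$ the \emph{pattern} of $n$.  There are
  finitely many patterns.  For $g \in P$ let
  \[
    v_\pi(g) = g^{-\delta_r} f \cdots g^{-\delta_1} f .
  \]
  If $e_n$ is an entry of $z$, then $g_z^{\delta_j}(x_{j+1}) = f(x_j)$
  for all $j$, so $v_\pi(g_z)$ fixes $x_1 \in B_n$.

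  \emph{Step 2: the start.}  Let $\pi$ be the pattern of infinitely
  many $n$.  We claim that the open set $\{ g \in P : v_\pi(g) \neq \Id
  \}$ is dense in $P$.  Let $q$ be a finite restriction of a member of
  $P$.  Take $n$ of pattern $\pi$ above all numbers occurring in $q$,
  and take $x' \in O_{i_1}$ above all numbers occurring in $e_n$.  Then
  $q$ extends to some $g \in P$ with $g^{\delta_j}(x_{j+1}) = f(x_j)$
  for $j < r$ and $g^{\delta_r}(x') = f(x_r)$.  For this $g$ we have
  $v_\pi(g)(x_1) = x' \neq x_1$, which proves the claim.

  So there is a start $p$, whose domain includes $[0,n^*)$, such that
  $v_\pi(g) \neq \Id$ for every such $\pi$ and every $g \in P$
  extending $p$.

  \emph{Step 3: the entries.}  Beginning with $p$, we append entries of
  the form $e_n$ one at a time.  We keep the current plan $\sigma$
  admissible and maintain the following.
  \begin{itemize}
  \item[$(*)$] If $(x,y)$ is a returning pair in $\sigma$ and $(x',y')$
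    is a returning pair in some $e_{n'}$ with $n' \in D_\sigma$, then
    $y \not\ll y'$.
  \end{itemize}
  This holds trivially at the beginning.  Given $\sigma$, call $n \in
  D_\sigma$ \emph{terminal} if there are no returning pairs $(x,y) \in
  e_n$ and $(x',y') \in e_{n'}$ with $n' \in D_\sigma$ and $y \ll y'$.

  Suppose no $n \in D_\sigma$ is terminal.  Then each $e_n$ with $n \in
  D_\sigma$ consists of a single returning pair $(x,f(x))$, and we can
  choose among their targets an infinite chain $y_0 \ll y_1 \ll
  \cdots$.  Since $f(\rt(y_j)) = y_j$, Lemma \ref{lem:chain} gives a
  member of $G$ that agrees with $f$ infinitely often.  This is
  impossible, so there is a terminal $n$.  The plan $\sigma \concat
  e_n$ satisfies (A1) by Step 1 and (A2) by $(*)$.  It satisfies $(*)$
  again, because $n$ is terminal and $D_{\sigma \concat e_n} \subseteq
  D_\sigma$.

  Let $z \in Z$ be the resulting plan.  Infinitely many of the $n$ we
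  chose have the same pattern $\pi$.  Then $v_\pi(g_z) \in \langle G,f
  \rangle$ has infinitely many fixed points by Step 1, and it is not
  the identity by Step 2.  This is a contradiction.
\end{proof}

\section{Isomorphism Types}

\subsection{Laws and Centralizers}

\begin{proof}[Proof of Corollary \ref{cor:laws}]
  Let $G$ be a maximal cofinitary group.  By continuity, a law of $G$
  also holds in its closure.  By Theorem \ref{thm:oligo} and Lemma
  \ref{lem:EM} the closure contains a copy of $\Aut(\Q,<)$.  That group
  contains every countable free group, as these are left-orderable, so
  the law is trivial.

  The graph of a permutation that commutes with all of $G$ is a union
  of orbits of $G$ on $\N^2$.  There are only finitely many such unions.
\end{proof}

\subsection{A Maximal Cofinitary Group Containing Every Countable Group}

A much simpler use of labelled children proves Theorem
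\ref{thm:universal}.

\begin{proof}[Proof of Theorem \ref{thm:universal}]
  Let $H_z$, for $z \in {}^{\N}2$, be countable groups.  By enlarging
  them we may assume they are infinite.  Fix an injective map $(a,s)
  \mapsto c(a,s) > a$, defined for $a \in \N$ and finite binary
  sequences $s$ with $\lh(s) \geq a$.

  For each $z$, declare by recursion on $b$ that $b$ is a
  \emph{$z$-center} unless $b = c(a,s)$ for some $z$-center $a$ and
  some $s \subseteq z$.  The \emph{$z$-class} of a $z$-center $a$ is
  $\{a\} \cup \{ c(a, z \restrict n) : n \geq a \}$.  These classes
  partition $\N$ into infinite sets, and the $z$-centers are their
  least members.  If $z \neq z'$, then only finitely many numbers are
  neither $z$-centers nor $z'$-centers.  Indeed such a number is
  $c(a,s)$ with $s$ a common initial segment of $z$ and $z'$ and $a
  \leq \lh(s)$.

  Let $H_z$ act regularly on each $z$-class.  This defines an action of
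  the free product, in which nontrivial elements of the factors have no
  fixed points.  Any nontrivial element that is not conjugate into a
  factor is conjugate to a product $h_l \cdots h_1$, where $l \geq 2$,
  $h_i \in H_{z_i} \setminus \{1\}$, and $z_i \neq z_{i+1}$ with
  indices modulo $l$.

  Take a fixed point of this product, and let $b$ be the largest number
  on its evaluation path.  Reading the path cyclically, $b$ is reached
  by some $h_i$ and left by $h_{i+1}$.  Its two neighbors on the path
  differ from $b$, so they are smaller.  Hence $b$ is neither a
  $z_i$-center nor a $z_{i+1}$-center.  So the evaluation path of every
  fixed point meets one finite set, and there are only finitely many
  fixed points.  The action is therefore faithful and cofinitary.

  For the second statement, let the $H_z$ run through all isomorphism
  types of countable groups, and extend the resulting cofinitary group
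  to a maximal one by Zorn's lemma.
\end{proof}

\section{Definability}

\subsection{No Maximal Cofinitary Group Is Closed}
\label{sec:closed}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
  A maximal cofinitary group is oligomorphic by Theorem
  \ref{thm:oligo}, and a closed oligomorphic group is not cofinitary by
  Lemma \ref{lem:EM}.  This proves the first statement.

  Now let $H$ be a closed cofinitary group, let $K \subseteq \Sym(\N)$
  be eventually bounded by $f$, and let $G \subseteq HK$ be a cofinitary
  group.  By Lemmas \ref{lem:EM} and \ref{lem:stab} there is a finite
  $F$ such that $H_F$ has infinitely many orbits.  Write $H =
  \bigcup_{j \in \N} H_F t_j$, and put
  \[
    K_n = \{ k \in K : k(a) \leq f(a) + n \text{ for all } a \},
    \qquad
    X_n = \bigcup_{j \leq n} H_F t_j K_n .
  \]
  The sets $X_n$ increase and cover $G$.  For finite $A$ the set
  $K_n[A]$ is finite, so $X_n[A]$ is a union of finitely many
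  $H_F$-orbits.  List the finite subsets of $\N$ without repetition as
  $A_0, A_1, \ldots$, and choose $\beta(A_n) \notin X_n[A_n]$.  Each
  $g \in G$ is in $X_n$ for all large $n$, so $\beta$ is an escape
  function for $G$.  By Lemma \ref{lem:escape}, $G$ is not maximal.
\end{proof}

\subsection{The Groups With Prescribed Orbits Are $F_\sigma$}
\label{sec:Fsigma}

We return to the group $G$ and the notation of Subsection
\ref{sec:construction}.  For pairwise incomparable finite plans
$\sigma_1, \ldots, \sigma_k$ and a reduced word $w$ in $k$ variables,
let
\[
  W = \{ w(g_{z_1}, \ldots, g_{z_k}) : z_i \in Z \cap [\sigma_i] \} .
\]
There are countably many such sets, and their union is $G$.  So the
next lemma completes the proof of Theorem \ref{thm:prescribed}.

\begin{lemma}
  Each such set $W$ is closed in $\BS$.
\end{lemma}

\begin{proof}
  Let $z^j_i \in Z \cap [\sigma_i]$ for $j \in \N$.  For a word $v$
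  write $v_j$ for $v(g_{z^j_1}, \ldots, g_{z^j_k})$, and suppose that
  $w_j$ converges pointwise to $h \in \BS$.  Let $N$ be as in Lemma
  \ref{lem:tails}.

  By passing to a subsequence we can arrange that for each $i$ one of
  two things happens.  Either $z^j_i$ converges to a member of $Z \cap
  [\sigma_i]$, or there is $\ell$ such that the initial segments $z^j_i
  \restrict \ell$, for $j \in \N$, are pairwise distinct.  If the first
  alternative holds for every variable that occurs in $w$, then $h \in
  W$ by continuity.  We show that this must be the case.

  Otherwise write $w = w'' X_i^{\eps} w'$, where $X_i^{\eps}$ is the
  rightmost letter whose variable falls under the second alternative,
  witnessed by $\ell$.  Then $w'_j$ converges in $\Sym(\N)$ to a
  permutation $h'$.

  Fix a set $A \subseteq R \cap O_1$ of $\ell + \lh(w)$ numbers, all
  larger than $N$ and $\ell$.  The heights of the plans $z^j_i
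  \restrict \ell$ tend to infinity.  So for large $j$ only the entries
  of $z^j_i \restrict \ell$ can have a target in $A$, and fewer than
  $\ell$ members of $A$ are targets of $z^j_i$.  Passing to a
  subsequence, we get a set $A' \subseteq A$ of size $\lh(w)$ that
  contains no target of any $z^j_i$.  Each $a \in A'$ is a root and is
  not a source, so
  \[
    g_{z^j_i}^{\eps}(a) = c(a, \eps, z^j_i \restrict (a+1)) .
  \]
  This step crosses a tree edge backwards.  The labels are pairwise
  distinct, so its result tends to infinity with $j$.

  Continue the evaluation from these numbers through $w''$.  Pass to a
  subsequence along which each of the finitely many numbers visited is
  either constant or tends to infinity.  Say that $a \in A'$
  \emph{drops} at a letter of $w''$ if this is the first letter whose
  result is constant.  By Lemma \ref{lem:tails}(iii), for large $j$
  every step up to and including that letter is a backward crossing.
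  Backward steps along tree edges increase.  So at the drop a catch
  edge $(x,y_j)$ is crossed, where $x$ is constant and $y_j$ tends to
  infinity.

  Two members of $A'$ cannot drop at the same letter.  If they did,
  they would give two different catch edges $(x,y_j)$ and $(x',y'_j)$
  of one plan.  Both are in $O_1$, so they come from different entries.
  Then $y_j < x'$ or $y'_j < x$, which is false for large $j$.

  Since $|A'| > \lh(w'')$, some $a \in A'$ never drops.  Let $n =
  (h')^{-1}(a)$.  For large $j$ we have $w'_j(n) = a$, so $w_j(n)$ tends
  to infinity.  This contradicts the convergence of $w_j$.
\end{proof}

\chapter*{Abstract}

We prove that every maximal cofinitary group is oligomorphic, as is
each of its subgroups of index less than $\nonM$.  It follows that no
maximal cofinitary group is closed, or even $G_\delta$.  This answers
two questions of Kastermans and shows that the known $F_\sigma$
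examples have the least possible Borel complexity.

Conversely, we show in $\ZFC$ that every partition of $\N$ into
finitely many pieces is the orbit partition of an $F_\sigma$ maximal
cofinitary group.  We also show that no maximal cofinitary group
satisfies a nontrivial law, and that in $\ZFC$ there is one that
contains a copy of every countable group.

\end{document}
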